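\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\sE{{\mathcal E}}\def\sF{{\mathcal F}}\def\sG{{\mathcal G}}\def\sL{{\mathcal L}}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\1{{\bf 1}}\def\eps{\varepsilon}
\def\PI{\mathrm{PI}(\Phi)}\def\CAP{\mathrm{Cap}(\Phi)}\def\AT{\mathrm{AT}(\Phi)}
\def\NDL{\mathrm{NDL}(\Phi)}\def\EP{\mathrm{EP}(\Phi)}\def\HR{\mathrm{HR}(\Phi)}
\DeclareMathOperator*{\osc}{ess\,osc}

\begin{document}

\title{Heat kernel estimates and the resistance conjecture for\\ symmetric Markov processes with arbitrary jump measures}
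\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the symmetric Markov processes on a doubling metric measure space that satisfy near-diagonal heat kernel estimates and H\"older regularity with a given scale function. The process may have a diffusion part, and nothing is assumed in advance about its jump measure. The characterization consists of the Poincar\'e inequality, an upper bound for the capacity of annuli, and a bound on averages of the jump intensity. No cut-off Sobolev inequality is needed. In particular, the resistance conjecture, recently proved for diffusions and for stable-like processes, holds for all non-local Dirichlet forms under the usual tail bound. As applications, we remove the cut-off Sobolev inequality from the characterizations of the parabolic Harnack inequality and of sharp two-sided estimates with mixed polynomial growths. We also show that the Faber--Krahn inequality cannot replace the Poincar\'e inequality, even for upper bounds.
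\end{abstract}

\tableofcontents

\section{Introduction and main results}

Much of what is known about the paths of a Markov process comes from bounds on its transition density, the heat kernel. One would therefore like to recognize such bounds from the Dirichlet form, by conditions that can be checked and that survive bounded changes of the coefficients.

Consider a symmetric jump process on $\R^d$ whose jumping kernel is comparable to $|x-y|^{-d}\psi(|x-y|)^{-1}$. If the scaling indices of $\psi$ lie in $(0,2)$, the process needs time $\psi(r)$ to travel a distance $r$ \cite{CK}. Bae, Kang, Kim and Lee \cite{BKKL} allowed larger indices and showed that the correct scale function is
\begin{equation}\label{e:bkkl}
\Phi(r)=\frac{r^2}{2\int_0^r s\psi(s)^{-1}ds}.
\end{equation}
Two inequalities single out this function. The Poincar\'e constant of a ball of radius $r$ is at most $c\Phi(r)$, and the ball has a cut-off function of energy at most $cr^d/\Phi(r)$. The passage from there to the heat kernel in \cite{BKKL} uses the Euclidean structure and the pointwise form of the kernel. We ask whether the two inequalities suffice on their own.

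For diffusions this question is known as the \emph{resistance conjecture}; see \cite{GHL}. On manifolds, Gaussian bounds are equivalent to volume doubling and the Poincar\'e inequality \cite{Gr,SC}. For other scale functions, Barlow and Bass \cite{BB} added a cut-off Sobolev inequality, which requires a cut-off function to satisfy a weighted estimate against all functions of finite energy. This is hard to verify, and the conjecture says that a bound on the total energy of the cut-off function is enough. It was recently proved by Eriksson-Bique \cite{EB}.

For jump processes, the characterizations in \cite{BKKL2,CKW1,CKW2,CKW3,GHH1,GHH2} contain a cut-off Sobolev inequality or the related generalized capacity condition. Murugan \cite{Mu} replaced it by a capacity bound for stable-like processes, confirming a conjecture in \cite{GHH1}. His theorem assumes that the jumping kernel is comparable to $1/(V(x,d(x,y))\Phi(d(x,y)))$. This excludes the regime studied in \cite{BKKL}, where $\psi$ and $\Phi$ are not comparable, as well as singular kernels. Moreover, all these characterizations involve a bound on the intensity of long jumps at \emph{every} point. Such a bound fails in natural examples, such as kernels that blow up at a boundary \cite{CKSV}.

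In this paper we answer the question for every regular Dirichlet form without killing, and we find the necessary and sufficient replacement for the pointwise bound.

We now describe the setting. Let $(M,d)$ be a locally compact separable metric space whose balls $B(x,r)=\{y:d(x,y)<r\}$ are relatively compact. Let $\mu$ be a Radon measure with full support, and put $V(x,r)=\mu(B(x,r))$. Let $\Phi$ be an increasing homeomorphism of $[0,\infty)$. \emph{We always assume that there are $C,D,\beta_1,\beta_2>0$ such that, for $x\in M$ and $0<r\le R$,}
\begin{equation}\label{e:vd}
\frac{V(x,R)}{V(x,r)}\le C\Big(\frac Rr\Big)^{D},\qquad
C^{-1}\Big(\frac Rr\Big)^{\beta_1}\le\frac{\Phi(R)}{\Phi(r)}\le C\Big(\frac Rr\Big)^{\beta_2}.
\end{equation}
Let $(\sE,\sF)$ be a regular Dirichlet form on $L^2(\mu)$ without killing part. We use quasi-continuous versions of functions in $\sF$ and write $\partial f(x,y)=f(x)-f(y)$. Then $\sE(f):=\sE(f,f)=\sE_M(f)$, where
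\[
\sE_U(f):=\Gamma_c(f)(U)+\int_{U\times U}(\partial f)^2\,dJ .
\]
Here $\Gamma_c(f)$ is the energy measure of the strongly local part, and $J$ is the jump measure, a symmetric measure off the diagonal. The intensity of jumps of length at least $r$ is the measure
\[
\nu_r(A):=J\big(\{(x,y):x\in A,\ d(x,y)\ge r\}\big).
\]
Let $\sF_b=\sF\cap L^\infty$ and $\sF'=\sF_b+\R$, with constants having zero energy. For $U$ open, let $\sF_U=\{f\in\sF:f=0\text{ q.e. on }U^c\}$. A \emph{cut-off function for $U\subset U'$} is a function $\varphi\in\sF$ with $\1_U\le\varphi\le\1_{U'}$. For $B=B(x_0,r)$ we write $aB=B(x_0,ar)$, and $f_B$ is the $\mu$-average of $f$ over $B$.

\begin{defn}
In each condition below, the constants do not depend on the ball $B=B(x_0,r)$.
\begin{enumerate}
\item[(1)] $\PI$ holds if there are $C,\kappa\ge1$ such that
\[
\int_B(f-f_B)^2d\mu\le C\Phi(r)\,\sE_{\kappa B}(f),\qquad f\in\sF.
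\]
\item[(2)] $\CAP$ holds if there is a cut-off function $\varphi$ for $B\subset2B$ with $\sE(\varphi)\le C\mu(B)/\Phi(r)$.
\item[(3)] The \emph{averaged tail condition} $\AT$ holds if there are $C,\delta>0$ such that
\[
\nu_R(B)\le C\Big(\frac rR\Big)^{\delta}\frac{\mu(B)}{\Phi(r)},\qquad R\ge r .
\]
\end{enumerate}
\end{defn}

Let $X$ be the Hunt process of $(\sE,\sF)$ and $\tau_U$ its first exit time from $U$. Let $P^U_t$ be the semigroup of $X$ killed at $\tau_U$.

\begin{defn}
Again, the constants do not depend on $B=B(x_0,r)$.
\begin{enumerate}
\item[(1)] $\NDL$ holds if there are $c,\eps\in(0,1)$ such that, for $0<t\le\Phi(\eps r)$, the operator $P_t^B$ has a density satisfying
\[
p^B(t,x,y)\ge\frac{c}{V(x_0,\Phi^{-1}(t))}\qquad\text{for a.e. }x,y\in B(x_0,\eps\Phi^{-1}(t)).
\]
\item[(2)] $\EP$ holds if there are $C,\theta>0$ such that
\[
\P^x(\tau_B\le t)\le C\big(t/\Phi(r)\big)^\theta\qquad\text{for all }t>0\text{ and a.e. }x\in\tfrac12B.
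\]
\item[(3)] $\HR$ holds if there are $C,\theta>0$ with the following property. If $u\in\sF'$, $A\ge0$, and $|\sE(u,g)|\le A\|g\|_1$ for all bounded $g\in\sF_B$, then
\[
\osc_{B(x_0,s)}u\le C(s/r)^\theta\big(\|u\|_\infty+A\Phi(r)\big),\qquad 0<s\le r.
\]
\end{enumerate}
\end{defn}

Our main result is the following.

\begin{thm}\label{t:main}
The following statements are equivalent.
\begin{enumerate}
\item[(1)] $\PI$, $\CAP$ and $\AT$ hold.
\item[(2)] $\NDL$ and $\EP$ hold.
\item[(3)] $\NDL$ and $\HR$ hold.
\end{enumerate}
In this case $X$ is conservative. For each ball $B=B(x_0,r)$ and $0<t\le\Phi(r)$, the kernel $p^B(t,\cdot,\cdot)$ has a continuous version on $B\times B$, and
\begin{equation}\label{e:upper}
p^B(t,x,y)\le\frac{C}{\mu(B)}\Big(\frac{\Phi(r)}{t}\Big)^{D/\beta_1}.
\end{equation}
\end{thm}

\begin{remark}
(1) The bound \eqref{e:upper} matches $\NDL$ at $t=\Phi(\eps r)$. If $V(x,r)\asymp V(y,r)$ uniformly in $x,y,r$, then the global heat kernel is also bounded by $C/V(x,\Phi^{-1}(t))$; see Lemma \ref{l:nash}.

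(2) Statement (1) is unchanged if $\Gamma_c$ and $J$ are replaced by comparable measures. Hence (2) and (3) are stable under bounded perturbations, whatever the jump measure is.

(3) Reverse volume doubling and connectedness are not assumed. Thus the theorem covers graphs, compact spaces and ultrametric spaces.

(4) $\AT$ does not follow from $\PI$ and $\CAP$; see Example \ref{x:hardy}.
\end{remark}

The pointwise tail bound used in earlier work is
\begin{equation}\label{e:TJ}
\nu_r\le\frac{C}{\Phi(r)}\,\mu\qquad\text{for all }r>0 .
\end{equation}
It implies $\AT$ with $\delta=\beta_1$. Under \eqref{e:TJ}, the resistance conjecture holds in its literal form. The corresponding result in \cite{GHH2} requires the generalized capacity condition.

\begin{corollary}\label{c:TJ}
If \eqref{e:TJ} holds, then $\NDL$ is equivalent to $\PI$ and $\CAP$.
\end{corollary}

In the next two corollaries we assume that $\Gamma_c=0$, that $J(dx,dy)=J(x,y)\mu(dx)\mu(dy)$, and that reverse volume doubling holds:
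\begin{equation}\label{e:rvd}
V(x,R)\ge c(R/r)^{D'}V(x,r),\qquad x\in M,\ 0<r\le R,
\end{equation}
for some $c,D'>0$. The first corollary concerns the sharp estimates of \cite{BKKL} on general spaces. The chain condition means that, for every $n$, any $x,y$ are joined by $n$ steps of length at most $Cd(x,y)/n$. Put
\[
\sG(a,t,x,r)=\frac1{V(x,\Phi^{-1}(t))}\wedge\left(\frac{t}{V(x,r)\psi(r)}+\frac{\exp\big(-a\sup_{s>0}[r/s-t/\Phi(s)]\big)}{V(x,\Phi^{-1}(t))}\right).
\]

\begin{corollary}\label{c:mixed}
Assume also the chain condition and $\beta_1>1$. Let $\psi>\Phi$ be non-decreasing on $(0,\infty)$ and satisfy scaling bounds as in \eqref{e:vd}, with any positive indices. Then the following are equivalent.
\begin{enumerate}
\item[(1)] $\PI$ and $\CAP$ hold, and $J(x,y)\asymp 1/\big(V(x,d(x,y))\psi(d(x,y))\big)$.
\item[(2)] $X$ has a heat kernel, and there are $c,a_L,a_U>0$ such that, for $t>0$ and $x,y$ outside a properly exceptional set,
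\[
c^{-1}\sG(a_L,t,x,d(x,y))\le p(t,x,y)\le c\,\sG(a_U,t,x,d(x,y)).
\]
\end{enumerate}
\end{corollary}

The restriction $\beta_1>1$ comes from the off-diagonal estimates in \cite{BKKL2}, which we quote. It is absent from our other results.

Let $\mathrm{PHI}(\Phi)$ denote the parabolic Harnack inequality with space-time scaling $\Phi$, for globally non-negative caloric functions, as defined in \cite{CKW2}. Recall that UJS is the condition
\[
J(x,y)\le\frac{C}{V(x,r)}\int_{B(x,r)}J(z,y)\mu(dz),\qquad 0<r\le d(x,y)/2 .
\]

\begin{corollary}\label{c:PHI}
$\mathrm{PHI}(\Phi)$ holds if and only if $\PI$, $\CAP$ and $\mathrm{UJS}$ hold.
\end{corollary}

We comment on the proof. The idea of replacing multiplication by a cut-off function with a Whitney-type gluing, and of deducing a cut-off Sobolev inequality from it, is due to Eriksson-Bique \cite{EB}. Murugan \cite{Mu} adapted it to stable-like kernels. For a general $J$, jumps between distant Whitney balls cannot be compared with any other jumps. We estimate them one length scale at a time by a trace inequality. Each scale costs the energy in a thin shell around the gluing interface, and these costs are summable for a suitably chosen interface. We then run De Giorgi's iteration with measures in place of the usual tail terms. A logarithmic identity shows that the resulting condition on $J$ is also necessary.

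Section \ref{s:pre} collects tools, and Section \ref{s:FI} proves the cut-off Sobolev inequality. Sections \ref{s:ND} and \ref{s:nec} prove the two directions of Theorem \ref{t:main}. The corollaries are proved in Section \ref{s:app}, and Section \ref{s:ex} contains examples.

\medskip
\noindent{\it Notations}: The letters $c,C,c_0,c_1,\dots$ denote positive constants that depend only on the constants in the hypotheses and may change between occurrences. Further dependence is indicated. We write $f\asymp g$ if $c^{-1}g\le f\le cg$, and $A^t$ for the open $t$-neighborhood of a set $A$. We put
\[
\Gamma(f)(A)=\Gamma_c(f)(A)+\int_{A\times M}(\partial f)^2dJ,\qquad \sE^{(r)}(f)=\sE(f)+\frac{\|f\|_2^2}{\Phi(r)} .
\]
Thus $\Gamma(f)$ is a measure of total mass $\sE(f)$, and $\sE_U(f)\le\Gamma(f)(U)$.

\section{Preliminary}\label{s:pre}

\subsection{Basic properties of the Dirichlet form}

We use the following standard facts from \cite[Chapters 1--4]{FOT}. The measures $\Gamma(f)$ and $\nu_r$ do not charge sets of capacity zero. An inequality between quasi-continuous functions that holds a.e.\ on an open set holds q.e.\ there. The measures $\Gamma_c$ obey the chain rule, and the restriction of $\Gamma_c(f)$ to an open set depends only on $f$ on that set. The algebra $\sF'$ is stable under composition with Lipschitz maps, and $\sF_b$ is an ideal in it.

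\begin{lemma}\label{l:calc}
Let $v\in\sF'$ and $w\in\sF_b$, and put
\[
I(v;w)=\int v^2\,d\Gamma_c(w)+\int v(x)v(y)\,\partial w(x,y)^2\,J(dx,dy).
\]
\begin{enumerate}
\item[(1)] $\sE(vw)=\sE(v,vw^2)+I(v;w)$.
\item[(2)] If $|v|\le1$, then $\int w^2d\Gamma(v)\le2\sE(v,vw^2)+4\sE(w)$.
\item[(3)] If $w\ge0$ and $w=0$ on $\{v\le0\}$, then $\sE(v_+,w)\le\sE(v,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (2) the local parts are handled by the chain rule. For the jump part of (1), note that $(\partial(vw))^2-\partial v\,\partial(vw^2)=v(x)v(y)(\partial w)^2$.

For (2), write $\bar f=(f(x)+f(y))/2$. Then $\partial(vw^2)=\overline{w^2}\,\partial v+2\bar v\bar w\,\partial w$ and $\bar w^2\le\overline{w^2}$. By Cauchy--Schwarz, $Z=\int w^2d\Gamma(v)$ satisfies $Z\le\sE(v,vw^2)+2Z^{1/2}\sE(w)^{1/2}$, which gives (2).

In (3) we have $|v_--w|=v_-+w$. So $\sE(v_-+w)\le\sE(v_--w)$, that is, $\sE(v_-,w)\le0$.
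\end{proof}

For a ball $B$ and $\lambda>0$, let $G^B_\lambda=\int_0^\infty e^{-\lambda t}P^B_tdt$ and
\[
h_{B,\lambda}(x)=\lambda G_\lambda^B\1_B(x)=1-\E^x[e^{-\lambda\tau_B}].
\]
Then $h=h_{B,\lambda}$ belongs to $\sF_B$, satisfies $0\le h\le1$, and
\begin{equation}\label{e:h}
\sE(h,g)=\lambda\int(1-h)g\,d\mu,\qquad g\in\sF_B .
\end{equation}

\begin{remark}\label{r:cap}
In $\CAP$, the pair $B\subset2B$ may be replaced by $aB\subset bB$ for any fixed $0<a<b$. To pass from one pair to another, cover the inner ball by boundedly many small balls and take the maximum of their cut-off functions, using $\sE(f\vee g)\le\sE(f)+\sE(g)$.
\end{remark}

\subsection{Consequences of the Poincar\'e inequality}

In this subsection we assume $\PI$. Put $\alpha=\beta_1/D$. The first lemma is standard.

\begin{lemma}\label{l:nash}
Let $B=B(x_0,r)$. For $f\in\sF_B$,
\begin{equation}\label{e:FK}
\|f\|_2^2\le c\Big(\frac{\mu(\{f\ne0\})}{\mu(B)}\Big)^{\alpha}\Phi(r)\,\sE^{(r)}(f).
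\end{equation}
For $t\le\Phi(r)$, the operator $P^B_t$ has a density satisfying \eqref{e:upper} a.e. If $V(x,r)\asymp V(y,r)$ uniformly, then $X$ has a density bounded by $C/V(x,\Phi^{-1}(t))$.
\end{lemma}

\begin{proof}
For $0<a\le1$, cover $B$ by the balls of radius $ar$ centered at a maximal $ar$-separated subset of $B$. Their $\kappa$-dilates have bounded overlap, and each ball has measure at least $ca^D\mu(B)$. Applying $\PI$ on each gives
\[
\|f\|_2^2\le ca^{\beta_1}\Phi(r)\sE^{(r)}(f)+ca^{-D}\|f\|_1^2/\mu(B).
\]
For $a>1$ this is trivial. Optimizing in $a$ gives the Nash inequality
\[
\|f\|_2^{2+2\alpha}\le c\,\Phi(r)\sE^{(r)}(f)\big(\|f\|_1^2/\mu(B)\big)^\alpha .
\]
It implies \eqref{e:FK} by Cauchy--Schwarz, and \eqref{e:upper} by \cite[Theorem 2.1]{CKS}. If the volumes are uniformly comparable, we may cover all of $M$ instead of $B$. The Nash inequality then holds for all $f\in\sF$, and we take $r=\Phi^{-1}(t)$.
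\end{proof}

Fix $\delta\in(0,1\wedge\beta_1]$. For a measure $m$ that charges no set of capacity zero, define
\[
\|m\|_R=\sup_{z\in M,\ 0<s\le R}\Big(\frac Rs\Big)^\delta\frac{\Phi(s)\,m(B(z,s))}{V(z,s)} .
\]
By \eqref{e:vd} and a covering argument, for $r\le R$ and $K\ge1$,
\begin{equation}\label{e:norm}
\|m\|_r\le(r/R)^\delta\|m\|_R,\qquad\|m\|_{KR}\le c(K)\|m\|_R,\qquad\|\mu\|_R\le c\,\Phi(R).
\end{equation}
The exponent in $\AT$ can be decreased. So, when $\AT$ is assumed, we choose $\delta$ such that $\sup_r\|\nu_r\|_r<\infty$.

For $f\in\sF\cap C_c(M)$, put
\[
\omega(x,t)=\Big(\frac{\Phi(t)\,\Gamma(f)(B(x,\kappa t))}{V(x,t)}\Big)^{1/2},\qquad O(x,t)=\sum_{k\ge0}\omega(x,2^{-k}t).
\]
By $\PI$, the average of $f$ over a subset of $B(x,t)$ of comparable measure differs from $f_{B(x,t)}$ by at most $c\,\omega(x,t)$. Telescoping over dyadic radii, as in \cite{HK}, gives
\begin{equation}\label{e:tele}
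|f(x)-f_{B(x,t)}|\le c\,O(x,t),\qquad |f_{B(z,s)}-f_{B(x,t)}|\le c\,O(x,t),
\end{equation}
the latter whenever $d(x,z)<2s$ and $3s\le t$.

\begin{lemma}\label{l:trace}
Let $\|m\|_R\le1$ and $0<t\le R$.
\begin{enumerate}
\item[(1)] For $f\in\sF\cap C_c(M)$ and Borel $A$, we have $\int_AO(x,t)^2m(dx)\le c(t/R)^\delta\,\Gamma(f)(A^{\kappa t})$.
\item[(2)] For $f\in\sF$, we have $\int f^2dm\le c(t/R)^\delta\,\sE^{(t)}(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\le t$, Fubini's theorem, \eqref{e:vd} and \eqref{e:norm} give
\[
\int_A\omega(x,s)^2m(dx)\le c\int_{A^{\kappa s}}\frac{\Phi(s)\,m(B(z,\kappa s))}{V(z,s)}\,\Gamma(f)(dz)\le c\Big(\frac sR\Big)^\delta\Gamma(f)(A^{\kappa t}).
\]
Taking $s=2^{-k}t$ and using Minkowski's inequality proves (1). In the same way,
\[
\int|f_{B(x,t)}|^2m(dx)\le c(t/R)^\delta\Phi(t)^{-1}\|f\|_2^2.
\]
Together with (1) and \eqref{e:tele}, this proves (2) for $f\in\sF\cap C_c(M)$. Any $f\in\sF$ is a limit of such functions, both in norm and q.e., so (2) follows from Fatou's lemma.
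\end{proof}

\subsection{Partitions of unity}\label{s:part}

Let $\sigma:M\to[0,\infty)$ be Lipschitz with constant $1/(100\kappa)$, and let $\Omega=\{\sigma>0\}$. Choose a maximal family of points $x_i\in\Omega$ such that $d(x_i,x_j)\ge(s_i+s_j)/3$ for $i\ne j$, where $s_i=\sigma(x_i)$. Put $B_i=B(x_i,s_i)$.

By maximality, the balls $B_i$ cover $\Omega$. On $50\kappa B_i$ we have $s_i/2\le\sigma\le3s_i/2$. By \eqref{e:vd}, the balls $50\kappa B_i$ therefore have bounded overlap and form a locally finite family in $\Omega$. Write $i\sim k$ if $2B_i$ meets $3B_k$. In that case $0.9\le s_i/s_k\le1.1$, $B_i\subset7B_k$ and $B_k\subset7B_i$. So each index is related to boundedly many others.

Let $\varphi_i$ be cut-off functions for $B_i\subset2B_i$, and let $b_i\in\R$. Define on $\Omega$
\[
S=\frac{\sum_ib_i\varphi_i}{\sum_i\varphi_i},\qquad
\Gamma^\sigma(S)(A)=\Gamma_c(S)(A)+\int_{\{x\in A,\ d(x,y)<\sigma(x)\}}(\partial S)^2dJ .
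\]

\begin{lemma}\label{l:part}
On each open set with compact closure in $\Omega$, the function $S$ agrees with a function in $\sF_b$. With $o_k=\max_{i\sim k}|b_i-b_k|$,
\[
\Gamma^\sigma(S)\le c\,o_k^2\sum_{i\sim k}\Gamma(\varphi_i)\qquad\text{as measures on }B_k .
\]
\end{lemma}

\begin{proof}
On such an open set only finitely many $\varphi_i$ are non-zero, and $\sum\varphi_i\ge1$. This gives the first claim. On $3B_k$ we have $S-b_k=H((\varphi_i)_{i\sim k})$, where $H(u)=\sum(b_i-b_k)u_i/\sum u_i$. The partial derivatives of $H$ are bounded by $2o_k$ on the convex set $\{u_i\ge0,\ \sum u_i\ge1\}$. If $x\in B_k$ and $d(x,y)<\sigma(x)$, then $y\in3B_k$. So the estimate follows from the mean value theorem and the chain rule.
\end{proof}

\section{Functional inequalities}\label{s:FI}

In this section and the next we assume $\PI$, $\CAP$ and $\AT$.

\subsection{Localization of functions of finite energy}

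The next proposition is the key step. It cuts a function off without multiplying it by a cut-off function.

\begin{prop}\label{p:loc}
Let $B=B(x_0,r)$, $K=\kappa+2$ and $f\in\sF\cap C_c(M)$. There is $g\in\sF_b$ with $g=f$ on $B$, $g=0$ outside $2B$, and
\[
\sE^{(r)}(g)\le c\Lambda,\qquad\text{where}\quad\Lambda=\Gamma(f)(KB)+\frac1{\Phi(r)}\int_{KB}f^2d\mu .
\]
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Write $|x|=d(x_0,x)$. Averaging over $\rho\in[r,5r/4]$, we find $\rho$ in this interval with
\begin{equation}\label{e:shell}
\sum_{n\ge0}\Gamma(f)\big(\{x:\big||x|-\rho\big|<2^{-n}r\}\big)\le16\,\Gamma(f)(3B).
\end{equation}
Apply Subsection \ref{s:part} with $\sigma(x)=(|x|-\rho)_+/(100\kappa)$ and with $\varphi_i$ given by $\CAP$. Call $i$ \emph{inner} if $|x_i|<3r/2$. Let $b_i=f_{B_i}$ if $i$ is inner, and $b_i=0$ otherwise. Define
\[
g=f\ \text{ on }\Omega^c=\{|x|\le\rho\},\qquad g=S\ \text{ on }\Omega .
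\]
For inner $i$ we have $7\kappa B_i\subset2B$. Hence $g=0$ outside $2B$, and $\|g\|_2^2\le c\int_{2B}f^2d\mu$ by bounded overlap.

\emph{Step 2: the local part and short jumps.} By Lemma \ref{l:part},
\[
\Gamma^\sigma(S)(\Omega)\le c\sum_ko_k^2\,\mu(B_k)/\Phi(s_k).
\]
If all $i\sim k$ are inner, the $k$-th term is at most $c\,\Gamma(f)(7\kappa B_k)$ by $\PI$. These terms sum to at most $c\,\Gamma(f)(2B)$. If no $i\sim k$ is inner, then $o_k=0$. Each remaining $k$ has $x_k\in2B$ and $s_k\asymp r$. There are boundedly many such $k$, and $o_k^2\le c\mu(B)^{-1}\int_{2B}f^2d\mu$ for them. Therefore
\begin{equation}\label{e:short}
\Gamma^\sigma(S)(\Omega)\le c\Lambda .
\end{equation}

\emph{Step 3: all jumps.} We claim that
\begin{equation}\label{e:jumps}
\int(\partial g)^2dJ\le c\Lambda .
\end{equation}
Pairs with $d(x,y)<\sigma(x)\vee\sigma(y)$ are controlled by \eqref{e:short} and the symmetry of $J$. Pairs in $\Omega^c\times\Omega^c$ contribute at most $\Gamma(f)(2B)$.

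Let $t_n=2^{-n}r/(1000\kappa)$. By \eqref{e:tele}, $|g(x)|\le|f_{B(x,r)}|+c\,O(x,r)$ on $2B$. Since $\|\nu_{t_0}\|_{2r}\le c$, Lemma \ref{l:trace}(1) shows that pairs with $d(x,y)\ge t_0$ contribute at most
\[
4\int_{2B}g^2d\nu_{t_0}\le c\,\frac{\nu_{t_0}(2B)}{\mu(B)}\int_{3B}f^2d\mu+c\,\Gamma(f)(KB)\le c\Lambda .
\]

Every remaining pair has at least one point in $\Omega$ and satisfies
\[
\sigma(x)\vee\sigma(y)\le d(x,y),\qquad t_{n+1}\le d(x,y)<t_n\quad\text{for some }n\ge0.
\]
Then both points lie in the shell $A_n=\{z:\big||z|-\rho\big|<100\kappa t_n\}\subset2B$. If $z\in A_n\cap2B_i$, then $i$ is inner and $3s_i\le4t_n$. So \eqref{e:tele} gives $|g-f|\le c\,O(\cdot,4t_n)$ on $A_n$. For the pair $(x,y)$ this yields
\[
|\partial g(x,y)|\le|\partial f(x,y)|+c\,O(x,4t_n)+c\,O(y,4t_n).
\]
By Lemma \ref{l:trace}(1), the remaining pairs contribute at most
\[
c\,\Gamma(f)(2B)+c\sum_{n\ge0}\int_{A_n}O(x,4t_n)^2\,\nu_{t_{n+1}}(dx)
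\le c\,\Gamma(f)(2B)+c\sum_{n\ge0}\Gamma(f)\big(A_n^{4\kappa t_n}\big).
\]
Since $104\kappa t_n<2^{-n}r$, the last sum is bounded by \eqref{e:shell}. This proves \eqref{e:jumps}.

\emph{Step 4: $g$ belongs to $\sF$.} Let $T_\eps(a)=\operatorname{sgn}(a)(|a|-\eps)_+$ and $e_\eps=T_\eps(g-f)$. As $f$ is uniformly continuous, $g(x)-f(x)\to0$ uniformly as $\sigma(x)\to0$. Thus $e_\eps$ vanishes outside a compact subset of $\Omega$. Near that set it agrees with a function in $\sF_b$, by Lemma \ref{l:part}. Multiplying that function by a suitable element of $\sF\cap C_c(M)$ shows that $e_\eps\in\sF_b$.

We have $\Gamma_c(e_\eps)\le\1_\Omega\Gamma_c(S-f)$ and $|\partial e_\eps|\le|\partial g|+|\partial f|$. So $\sE(e_\eps)$ is bounded uniformly in $\eps$. Also $e_\eps\to g-f$ uniformly, with supports in a fixed compact set. Hence $g\in\sF$, $g$ is quasi-continuous, and $e_\eps\to g-f$ weakly in $\sF$.

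The set $\{u\in\sF:\Gamma_c(u)(\Omega^c)=0\}$ is a closed subspace containing every $e_\eps$, so it contains $g-f$. Consequently
\[
\Gamma_c(g)(M)=\Gamma_c(f)(\Omega^c)+\Gamma_c(S)(\Omega)\le c\Lambda .
\]
Together with \eqref{e:jumps} and Step 1, this completes the proof.
\end{proof}

\subsection{Cut-off Sobolev inequality}

\begin{lemma}\label{l:pot}
For every $B=B(x_0,r)$ there is a cut-off function $e$ for $B\subset2B$ such that, for all $f\in\sF\cap C_c(M)$,
\[
\int_{7B}f^2d\Gamma(e)\le c\Big(\Gamma(f)(7KB)+\frac1{\Phi(r)}\int_{7KB}f^2d\mu\Big).
\]
\end{lemma}

\begin{proof}
Let $e$ minimize $\sE^{(r)}$ among the functions in $\sF_{2B}$ that equal $1$ q.e.\ on $B$. Then $0\le e\le1$, and
\begin{equation}\label{e:EL}
\sE(e,w)=-\Phi(r)^{-1}\int ew\,d\mu\qquad\text{if }w\in\sF_{2B}\text{ vanishes q.e. on }B .
\end{equation}
Let $f_0$ and $f_1$ be the functions given by Proposition \ref{p:loc} for the balls $7B$ and $B$, respectively, and let $f_2=f_0-f_1$. Then $f_1=0$ outside $2B$, $f_2=0$ on $B$, and $f=f_1+f_2$ on $7B$.

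We may take $w=(1-e)f_1^2$ and $w=ef_2^2$ in \eqref{e:EL}. This gives
\[
\sE(1-e,(1-e)f_1^2)\le\Phi(r)^{-1}\|f_1\|_2^2,\qquad\sE(e,ef_2^2)\le0 .
\]
By Lemma \ref{l:calc}(2), $\int f_j^2d\Gamma(e)\le4\sE^{(r)}(f_j)$ for $j=1,2$. The bounds in Proposition \ref{p:loc} finish the proof.
\end{proof}

Combining many small cut-off functions makes the constant small, in the spirit of the self-improvement argument in \cite{AB}.

\begin{thm}\label{t:CS}
Let $x_0\in M$, $R>0$ and $0<s\le\ell$. There is a cut-off function $\varphi$ for $B(x_0,R)\subset B(x_0,R+\ell)$ such that
\[
\int f^2d\Gamma(\varphi)\le c\,(s/\ell)^\delta\,\sE^{(s)}(f),\qquad f\in\sF .
\]
\end{thm}

\begin{proof}
Replacing $s$ by $s/10$, we may assume $s\le\ell/10$. Let $\chi:M\to[0,1]$ be $(3/\ell)$-Lipschitz, equal to $1$ on $B(x_0,R+\ell/3)$ and to $0$ outside $B(x_0,R+2\ell/3)$. Apply Subsection \ref{s:part} with $\sigma\equiv s$, $b_i=\chi(x_i)$, and $\varphi_i$ given by Lemma \ref{l:pot}. Then $\varphi=S$ is a cut-off function for the required pair, $|\varphi-\chi|\le6s/\ell$, and $o_k\le cs/\ell$.

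Let $f\in\sF\cap C_c(M)$. The balls $7KB_i$ have bounded overlap. So Lemmas \ref{l:part} and \ref{l:pot} give
\[
\int f^2d\Gamma^\sigma(\varphi)\le c(s/\ell)^2\sum_i\int_{7B_i}f^2d\Gamma(\varphi_i)\le c(s/\ell)^2\sE^{(s)}(f).
\]
If $d(x,y)\ge s$, then $|\partial\varphi(x,y)|\le1\wedge(15\,d(x,y)/\ell)$. By Lemma \ref{l:trace}(2) and $\delta\le1$, these pairs contribute at most
\[
c\sum_{j\ge0:\,2^js\le\ell}\Big(\frac{2^js}{\ell}\Big)^2\int f^2d\nu_{2^js}
\le c\sE^{(s)}(f)\sum_{j\ge0:\,2^js\le\ell}\Big(\frac{2^js}{\ell}\Big)^22^{-j\delta}
\le c\Big(\frac s\ell\Big)^\delta\sE^{(s)}(f).
\]
Fatou's lemma extends the inequality to all $f\in\sF$.
\end{proof}

\section{Exit times and near-diagonal estimates}\label{s:ND}

\subsection{Upper bounds for subsolutions and exit probabilities}

\begin{lemma}\label{l:DG}
There are $c,\theta>0$ with the following property. Let $B=B(x_0,r)$, $\|m\|_r\le1$, and $u\in\sF'$ with $u\le1$. Suppose that $\sE(u,g)\le\int g\,dm$ for all bounded non-negative $g\in\sF_B$. Then
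\[
u\le c\,a^\theta\ \text{ a.e. on }\tfrac12B,\qquad\text{where}\quad a=\mu(B\cap\{u>0\})/\mu(B).
\]
\end{lemma}

\begin{proof}
Fix $b\in(0,1]$. For $n\ge0$, put
\[
r_n=(1+2^{-n})r/2,\quad\ell_n=2^{-n-3}r,\quad B_n=B(x_0,r_n),\quad v_n=\big(u-b(1-2^{-n})\big)_+ .
\]
Note that $r_n=r_{n+1}+2\ell_n$. Let $\varphi_n$ be a cut-off function for $B_{n+1}\subset B(x_0,r_{n+1}+\ell_n)$. We take $\varphi_0$ from Remark \ref{r:cap}. For $n\ge1$ we take $\varphi_n$ from Theorem \ref{t:CS}, with a parameter $s_n\le\ell_n$ chosen below. Define
\[
g_n=\varphi_nv_n,\qquad Y_n=\frac{\Phi(r)\sE^{(r)}(g_n)}{\mu(B)},\qquad a_n=\frac{\mu(\{g_n>0\})}{\mu(B)}\le a .
\]
By Lemma \ref{l:calc}(1) and (3),
\begin{equation}\label{e:cacc}
\sE(g_n)\le\int g_n\,dm+I(v_n;\varphi_n).
\end{equation}
Since $0\le v_0\le1$, this gives $Y_0\le c_0$.

Let $n\ge1$. On $B_n$ we have $v_n\le v_{n-1}=g_{n-1}$, and $g_{n-1}\ge b2^{-n}$ wherever $g_n>0$. Hence
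\begin{equation}\label{e:cheb}
g_n\le g_{n-1},\qquad g_n\le(2^n/b)\,g_{n-1}^2,\qquad a_n\le(2^n/b)^2Y_{n-1}.
\end{equation}
The measure $\Gamma_c(\varphi_n)$ is carried by $B_n$. If $d(x,y)<\ell_n$ and $\partial\varphi_n(x,y)\ne0$, then $x,y\in B_n$. For longer jumps we use $v_n(x)v_n(y)(\partial\varphi_n)^2\le g_n(x)+g_n(y)$. Thus
\[
I(v_n;\varphi_n)\le\int g_{n-1}^2d\Gamma(\varphi_n)+2\int g_n\,d\nu_{\ell_n}.
\]
Now \eqref{e:cacc}, \eqref{e:cheb}, Theorem \ref{t:CS} and Lemma \ref{l:trace}(2) give, with $c_1\ge1$,
\[
\sE(g_n)\le c_1(2^n/b)(s_n/\ell_n)^\delta\,\sE^{(s_n)}(g_{n-1}).
\]

Put $\gamma=\beta_2(1+1/\delta)$, and fix $\eps\in(0,1/2)$ with $2^{\gamma+\alpha}(2\eps)^{\alpha/2}\le1$. Choose $s_n$ so that $c_1(2^n/b)(s_n/\ell_n)^\delta=\eps$. Then $\Phi(r)/\Phi(s_n)\le c(2^n/b)^\gamma$. Applying \eqref{e:FK} to $g_{n-1}$, we obtain
\begin{equation}\label{e:rec}
Y_n\le\big(\eps+c_2(2^n/b)^\gamma a_{n-1}^\alpha\big)Y_{n-1}.
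\end{equation}

Suppose that $Y_j\le c_0(2\eps)^j$ for all $j<n$. Then $a_{n-1}\le c(2^n/b)^2(2\eps)^n$, by \eqref{e:cheb} if $n\ge2$ and trivially if $n=1$. Using also $a_{n-1}\le a$, we get
\[
c_2(2^n/b)^\gamma a_{n-1}^\alpha\le c_3\,a^{\alpha/2}b^{-\gamma-\alpha}\big(2^{\gamma+\alpha}(2\eps)^{\alpha/2}\big)^n\le c_3\,a^{\alpha/2}b^{-\gamma-\alpha}.
\]
If the right-hand side is at most $\eps$, then \eqref{e:rec} and induction give $Y_n\le c_0(2\eps)^n$ for all $n$. In that case $u\le b$ a.e.\ on $\frac12B$.

So we may take $b=(c_3a^{\alpha/2}/\eps)^{1/(\gamma+\alpha)}$ whenever this number lies in $(0,1]$. In the other cases the conclusion is trivial.
\end{proof}

\begin{prop}\label{p:EP}
$\EP$ holds, and $X$ is conservative.
\end{prop}

\begin{proof}
Let $B=B(x_0,r)$. We may assume that $b=(t/\Phi(r))^{1/3}<1$. Put $z=1-h_{B,1/t}$. By \eqref{e:h}, $\sE(z,g)=-t^{-1}\int zg\,d\mu$ for $g\in\sF_B$.

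Let $B'=B(x_1,r/4)$ with $x_1\in\frac12B$, and let $\varphi$ be the cut-off function for $B'\subset2B'$ from $\CAP$. Lemma \ref{l:calc}(1) gives
\[
0\le\sE(z\varphi)\le-t^{-1}\int z^2\varphi^2d\mu+\sE(\varphi).
\]
Therefore $\int_{B'}z^2d\mu\le cb^3\mu(B')$, and so $\mu(B'\cap\{z>b\})\le cb\,\mu(B')$. Lemma \ref{l:DG}, applied to $z-b$ with $m=0$, shows that $z\le b+cb^\theta$ a.e.\ on $\frac12B'$. Hence this holds a.e.\ on $\frac12B$.

Since $\P^x(\tau_B\le t)\le\exp(1)\,z(x)$, we obtain $\EP$. Letting $r\to\infty$ shows that the lifetime is infinite.
\end{proof}

\subsection{H\"older regularity}

The following identity is used here and in Section \ref{s:nec}. If $U\in\sF'$ is bounded below by a positive constant and $\varphi\in\sF_b$, then Lemma \ref{l:calc}(1) gives
\begin{equation}\label{e:log}
I(U;\varphi/U)=\sE(\varphi)-\sE(U,\varphi^2/U).
\end{equation}

\begin{lemma}\label{l:growth}
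There is $\eta\in(0,1/8)$ with the following property. Let $B=B(x_0,r)$, $\|m\|_r\le\eta$, and $u\in\sF'$ with $0\le u\le1$. Suppose that $\sE(u,g)\ge-\int g\,dm$ for all bounded non-negative $g\in\sF_{2\kappa B}$. If $\mu(B\cap\{u\ge1/2\})\ge\mu(B)/2$, then $u\ge\eta/2$ q.e.\ on $\frac12B$.
\end{lemma}

\begin{proof}
Let $U=u+\eta$, and let $\varphi$ be the cut-off function for $\kappa B\subset2\kappa B$ from $\CAP$. Since $(\log a-\log b)^2\le(a-b)^2/(ab)$ for $a,b>0$, identity \eqref{e:log} gives
\[
\sE_{\kappa B}(\log U)\le I(U;\varphi/U)\le\sE(\varphi)+\eta^{-1}m(2\kappa B)\le c\mu(B)/\Phi(r),
\]
with $c$ independent of $\eta$. By $\PI$, the average of $(\partial\log U)^2$ over $B\times B$ is bounded. If $u(x)\ge1/2$ and $u(y)<\eta$, then $\partial\log U(x,y)\ge\log(1/(4\eta))$. Hence
\[
\mu(B\cap\{u<\eta\})\le c\mu(B)/\log^2(1/(4\eta)).
\]
Apply Lemma \ref{l:DG} to $1-u/\eta$ and $m/\eta$. For small $\eta$ it gives $1-u/\eta\le1/2$ a.e., and hence q.e., on $\frac12B$.
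\end{proof}

We now use the usual oscillation argument for non-local equations (see \cite{Ka}), treating the tails as measures.

\begin{prop}\label{p:HR}
$\HR$ holds.
\end{prop}

\begin{proof}
Normalize so that $\|u\|_\infty+A\Phi(r)\le1/2$. Let $q\in(0,1/(8\kappa)]$ and $\theta\in(0,\delta/2]$ be chosen below. Put $B_0=M$ and $B_n=B(x_0,q^nr)$ for $n\ge1$. It suffices to construct closed intervals $I_1\supset I_2\supset\cdots$ with $|I_n|=q^{\theta(n-1)}$ such that $u\in I_n$ q.e.\ on $B_n$. Start with $I_0=I_1=[-1/2,1/2]$.

Suppose that $I_1,\dots,I_n$ are constructed. Let $\rho=2q^{n+1}r$ and $B'=B(x_0,\rho)$, so that $2\kappa B'\subset\frac12B_n$. One of the functions $(u-\min I_n)/|I_n|$ and $(\max I_n-u)/|I_n|$ is at least $1/2$ on at least half of $B'$. Call it $v$, and put $\tilde v=(v\vee0)\wedge1$.

We have $\tilde v=v$ on $B_n$, and $|\tilde v-v|\le q^{-\theta j}$ on $B_{n-j}\setminus B_{n-j+1}$ for $1\le j\le n$. For bounded non-negative $g\in\sF_{2\kappa B'}$, it follows that
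\[
\sE(\tilde v,g)=\sE(v,g)-2\int g(x)(\tilde v-v)(y)\,J(dx,dy)\ge-\int g\,dm,
\]
where
\[
m=\frac{q^{-\theta n}}{\Phi(r)}\,\mu+2\sum_{j=1}^nq^{-\theta j}\,\nu_{q^{n-j+1}r/2}.
\]
By \eqref{e:norm} and $\AT$,
\[
\|m\|_\rho\le c\,q^{\delta(n+1)-\theta n}+c\sum_{j\ge1}q^{(\delta-\theta)j}\le c_1q^{\delta/2},
\]
where $c_1$ does not depend on $n$, $q$ or $\theta$.

Choose $q$ with $c_1q^{\delta/2}\le\eta$, and then $\theta$ with $q^\theta\ge1-\eta/2$. Lemma \ref{l:growth} gives $\eta/2\le v\le1$ on $\frac12B'=B_{n+1}$. This provides $I_{n+1}$.
\end{proof}

\subsection{Near-diagonal lower bound}

As in \cite{GT}, we apply the elliptic estimate to the semigroup and regard the time derivative as a right-hand side.

\begin{prop}\label{p:NDL}
For $B=B(x_0,r)$ and $t\le\Phi(r)$, the kernel $p^B(t,\cdot,\cdot)$ has a continuous version on $B\times B$. Moreover, $\NDL$ holds.
\end{prop}

\begin{proof}
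Let $\sL$ be the generator of $(P_t^B)$. For $f\in L^2(B)$ put $u=P^B_{t/2}f$, so that $\sL u=P^B_{t/4}\sL P^B_{t/4}f$. By \eqref{e:upper} and the spectral theorem,
\[
\|u\|_\infty+\Phi(r)\|\sL u\|_\infty\le c_1\mu(B)^{-1/2}\|f\|_2,
\]
where $c_1$ depends on $t$ and $r$ only through an upper bound for $\Phi(r)/t$.

By $\HR$, applied in balls contained in $B$, the function $u$ has a continuous version on $B$. So $u(x)=\langle k_x,f\rangle$ for some $k_x\in L^2(B)$ independent of $f$. The estimate in $\HR$ is uniform over $\|f\|_2\le1$. Hence $x\mapsto k_x$ is continuous, and
\begin{equation}\label{e:kx}
\|k_x-k_y\|_2\le cc_1(s/r)^\theta\mu(B)^{-1/2},\qquad x,y\in B(x_0,s),\ s\le r.
\end{equation}
Thus $p^B(t,x,y)=\langle k_x,k_y\rangle$ is a continuous density of $P^B_t$.

By $\EP$, there is $\eps_0\in(0,1)$ such that $\langle k_x,\1_B\rangle\ge1/2$ on $\frac12B$ when $t=\Phi(\eps_0r)$. Then $\|k_x\|_2^2\ge1/(4\mu(B))$ there. By \eqref{e:kx}, there is $\eps_1\in(0,1/2)$ such that, for this $t$ and $x,y\in\eps_1B$,
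\[
p^B(t,x,y)=\tfrac12\big(\|k_x\|_2^2+\|k_y\|_2^2-\|k_x-k_y\|_2^2\big)\ge\frac1{8\mu(B)} .
\]
For a general $t\le\Phi(\eps_0r)$, apply this bound to the ball $B(x_0,\Phi^{-1}(t)/\eps_0)\subset B$. Domain monotonicity and \eqref{e:vd} give $\NDL$ with $\eps=\eps_0\wedge\eps_1$.
\end{proof}

\section{Necessity of the conditions}\label{s:nec}

We now drop the assumptions of Sections \ref{s:FI} and \ref{s:ND}. The first proposition is known for pure-jump forms with a kernel; compare \cite{CKW2}. We give a proof that works for any jump measure.

\begin{prop}\label{p:PIcap}
$\NDL$ implies $\PI$ and $\CAP$.
\end{prop}

\begin{proof}
Let $B=B(x_0,r)$, $\lambda=1/\Phi(r)$, $G=G^B_\lambda$ and $h=h_{B,\lambda}$. Integrate $\NDL$ over $t\in[\Phi(\eps r)/2,\Phi(\eps r)]$. This gives a constant $\eps'\in(0,1)$ such that, with $B'=\eps'B$,
\begin{equation}\label{e:G}
\mu(dx)G(x,dy)\ge\frac{c\,\mu(dx)\mu(dy)}{\lambda\mu(B)}\ \text{ on }B'\times B',\qquad h\ge c_1\ \text{ on }B'.
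\end{equation}
By \eqref{e:h}, $\sE(h)\le\lambda\mu(B)$. So the function $1\wedge(h/c_1)$ and Remark \ref{r:cap} give $\CAP$.

Let $f\in\sF_b$. Since $0\le h\le\1_B$, Lemma \ref{l:calc}(1) and \eqref{e:h} give
\[
\sE^{(r)}(hf)\le\lambda\int hf^2d\mu+\sE_B(f).
\]
Use $w=hf$ in the variational formula
\[
\lambda^2\langle Gf,f\rangle=\sup_{w\in\sF_B}\big(2\lambda\langle f,w\rangle-\sE^{(r)}(w)\big).
\]
We obtain
\[
\sE_B(f)\ge\lambda\int hf^2d\mu-\lambda^2\langle Gf,f\rangle=\frac{\lambda^2}{2}\iint\partial f(x,y)^2\,G(x,dy)\mu(dx).
\]
By \eqref{e:G}, the right-hand side is at least $c\lambda\int_{B'}(f-f_{B'})^2d\mu$. Truncation extends this to all $f\in\sF$, which is $\PI$ with $\kappa=1/\eps'$.
\end{proof}

\begin{prop}\label{p:AT}
$\CAP$ and $\EP$ imply $\AT$.
\end{prop}

\begin{proof}
Let $B=B(x_0,r)$ and $W=B(x_0,R)$ with $R\ge4r$. Put $\lambda=1/\Phi(r)$ and $z=1-h_{W,\lambda}$. Then $z=1$ q.e.\ outside $W$. By $\EP$, we have a.e., and hence q.e., on $B$
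\[
z(x)=\int_0^\infty\lambda e^{-\lambda t}\,\P^x(\tau_W\le t)\,dt\le b:=c\,(r/R)^{\theta\beta_1}.
\]

Apply \eqref{e:log} with $U=z+b$ and the cut-off function $\varphi$ for $B\subset2B$ from $\CAP$. On $B\times W^c$, the integrand in the jump part of $I(U;\varphi/U)$ equals $U(y)/U(x)$, which is at least $1/(2b)$. By \eqref{e:h},
\[
-\sE(U,\varphi^2/U)=\lambda\int z\varphi^2U^{-1}d\mu\le\lambda\mu(2B).
\]
Therefore
\[
J(B\times W^c)\le2b\big(\sE(\varphi)+\lambda\mu(2B)\big)\le c\,(r/R)^{\theta\beta_1}\mu(B)/\Phi(r).
\]
Since $\nu_{2R}(B)\le J(B\times W^c)$, this proves $\AT$ for jump lengths at least $8r$. Lengths between $r$ and $8r$ follow by covering $B$ with boundedly many balls of radius $r/8$.
\end{proof}

\begin{prop}\label{p:HREP}
$\NDL$ and $\HR$ imply $\EP$.
\end{prop}

\begin{proof}
We may assume that $\theta\le\beta_1$ in $\HR$. Fix $x_0$ and $t$, let $s=\Phi^{-1}(t)$, and put
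\[
Z=1\vee\sup_{v\le t}d(x_0,X_v)/s ,
\]
with $Z=\infty$ if the lifetime is at most $t$.

Let $a\ge1/\eps'$, with $\eps'$ as in \eqref{e:G}. Put $W=B(x_0,as)$, $\lambda=1/\Phi(as)$ and $h=h_{W,\lambda}$. By \eqref{e:G}, $h\ge c_1$ on $B(x_0,s)$. By \eqref{e:h}, $h-P^W_th\le\lambda t\le ca^{-\theta}$. By \eqref{e:h} and $\HR$,
\[
|h(y)-h(x)|\le ca^{-\theta}\big(1\vee d(x_0,y)/s\big)^\theta\qquad\text{for q.e. }x\in B(x_0,s),\ y\in W.
\]
Insert these bounds into the identity
\[
h(x)\,\P^x(\tau_W\le t)=h(x)-P_t^Wh(x)+\E^x\big[h(X_t)-h(x);\,t<\tau_W\big].
\]
For a.e.\ $x\in B(x_0,s)$, we get
\begin{equation}\label{e:Z}
\P^x(Z>a)\le c_2a^{-\theta}\big(1+\E^x[Z^\theta;Z\le a]\big).
\end{equation}
Using rational $a$ and right-continuity, we may take the null set independent of $a$. After enlarging $c_2\ge1$, inequality \eqref{e:Z} holds for all $a\ge1$.

Let $\gamma=\theta/(4c_2)$. Multiply \eqref{e:Z} by $\gamma a^{\gamma-1}$ and integrate over $[1,N]$. Since $c_2\gamma/(\theta-\gamma)\le1/2$, this gives
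\[
\E^x[(Z\wedge N)^\gamma]-1\le\tfrac12\big(1+\E^x[(Z\wedge N)^\gamma]\big).
\]
Hence $\E^x[Z^\gamma]\le3$. For $r\ge s$ and a.e.\ $x\in B(x_0,s)$, it follows that
\[
\P^x(\tau_{B(x_0,r)}\le t)\le3(s/r)^\gamma\le c\,(t/\Phi(r))^{\gamma/\beta_2}.
\]
For $r<s$ the final bound is trivial. Applying it to balls of radius $r/2$ centered at a countable dense subset of $B(x_0,r/2)$ gives $\EP$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:main}.}
By Propositions \ref{p:EP}, \ref{p:HR}, \ref{p:NDL} and Lemma \ref{l:nash}, statement (1) implies (2), (3) and the final assertions. Proposition \ref{p:HREP} shows that (3) implies (2). Propositions \ref{p:PIcap} and \ref{p:AT} show that (2) implies (1).\qed

\section{Application to off-diagonal estimates and the Harnack inequality}\label{s:app}

\noindent{\bf Proof of Corollary \ref{c:TJ}.}
Since \eqref{e:TJ} implies $\AT$, this follows from Theorem \ref{t:main} and Proposition \ref{p:PIcap}.\qed

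\medskip
The results quoted below state their bounds at all points outside one properly exceptional set. Our bounds give this formulation in the standard way. For a fixed ball they hold q.e.\ by quasi-continuity. One then uses countably many balls, with rational radii and centers in a dense set, together with domain monotonicity.

\medskip
\noindent{\bf Proof of Corollary \ref{c:mixed}.}
By \cite[Theorem 2.17]{BKKL2}, under the present assumptions statement (2) is equivalent to the conjunction of the two-sided bound on $J$, $\PI$, and
\begin{equation}\label{e:E}
\E^x[\tau_{B(x,r)}]\asymp\Phi(r).
\end{equation}

Assume (1). Since $\psi>\Phi$, summation over dyadic annuli gives \eqref{e:TJ}, so Theorem \ref{t:main} applies. The lower bound in \eqref{e:E} follows from $\EP$. For the upper bound, let $B$ be a ball of radius $r$. By \eqref{e:upper} for the ball $NB$ and \eqref{e:rvd},
\[
P^B_{\Phi(Nr)}\1_B\le C\mu(B)/\mu(NB)\le1/2
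\]
for a large constant $N$. The Markov property then gives $\E^x[\tau_B]\le2\Phi(Nr)$.

Conversely, assume \eqref{e:E}. The function $u(x)=\E^x[\tau_{2B}]$ belongs to $\sF_{2B}$. It satisfies $u\ge c_1\Phi(r)$ on $B$ and $\sE(u)=\int u\,d\mu\le c\,\Phi(r)\mu(B)$. So $1\wedge(u/(c_1\Phi(r)))$ gives $\CAP$.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{c:PHI}.}
By the main theorem of \cite{CKW2}, under \eqref{e:vd} and \eqref{e:rvd}, $\mathrm{PHI}(\Phi)$ for a pure-jump form is equivalent to $\NDL$ and UJS. In view of Proposition \ref{p:PIcap} and Corollary \ref{c:TJ}, it suffices to derive \eqref{e:TJ} from UJS and $\CAP$.

Let $r=d(x,y)/4$, and let $\varphi$ be the cut-off function for $B(x,r)\subset B(x,2r)$ from $\CAP$. Using UJS in each variable,
\[
J(x,y)\le c\,\frac{J(B(x,r)\times B(y,r))}{V(x,r)V(y,r)}\le\frac{c\,\sE(\varphi)}{V(x,r)V(y,r)}\le\frac{c}{V(x,r)\Phi(r)} .
\]
Summation over dyadic annuli gives \eqref{e:TJ}.\qed

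\section{Examples}\label{s:ex}

In the first two examples Theorem \ref{t:main} applies although \eqref{e:TJ} fails.

\begin{example}
Let $\psi$ be as in \cite{BKKL}: non-decreasing, with lower scaling index $\beta_1>0$, a finite upper scaling index, and $\int_0^1s\psi(s)^{-1}ds<\infty$. Define $\Phi$ by \eqref{e:bkkl}. Then $\Phi\le\psi$, and $\Phi$ has scaling indices $\beta_1$ and $2$ \cite[Section 2]{BKKL}. Fix $0<\gamma<1\wedge\beta_1$. Let $J$ be a symmetric kernel on $\R^d$ with
\[
\frac{c^{-1}}{|x-y|^d\psi(|x-y|)}\le J(x,y)\le\frac{c}{|x-y|^d\psi(|x-y|)}\Big(1+\frac{|x-y|}{|x_d|\wedge|y_d|}\Big)^\gamma .
\]
Let $\sF$ be the closure of the compactly supported Lipschitz functions. The lower bound gives $\PI$ by \cite[Proposition 3.2]{BKKL}. Since $\gamma<1$, the upper bound gives
\[
\int_{B(z,r)}\int_{\rho\le|x-y|<2\rho}J(x,y)\,dy\,dx\le\frac{c\,r^d(1+\rho/r)^\gamma}{\psi(\rho)} .
\]
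Summing over dyadic $\rho$ with weights $1\wedge(\rho/r)^2$ gives $\CAP$ for a Lipschitz cut-off function. Summing over $\rho=2^jR$, $j\ge0$, gives $\AT$ with $\delta=\beta_1-\gamma$.

So the near-diagonal estimate $p(t,x,y)\asymp\Phi^{-1}(t)^{-d}$ and $\HR$ hold for all these kernels. When the upper bound on $J$ is attained, the intensity of long jumps is unbounded near $\{x_d=0\}$.
\end{example}

\begin{example}
Let $H$ be a hyperplane in $\R^d$, $d\ge2$, with surface measure $m_H$. By the trace theorem,
\[
\sE(f)=\int_{\R^d}|\nabla f|^2dx+\int_{H\times H}\frac{(f(x)-f(y))^2}{|x-y|^d}\,m_H(dx)m_H(dy)
\]
is a regular Dirichlet form on $H^1(\R^d)$, comparable to the Dirichlet integral. So $\PI$ and $\CAP$ hold with $\Phi(r)=r^2$. Also $\nu_R(B(z,r))\le cr^{d-1}/R$, which is $\AT$ with $\delta=1$. Here all jumps start from a set of measure zero.
\end{example}

The last two examples show the limits of the hypotheses.

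\begin{example}\label{x:hardy}
Let $d\ge3$, $\Phi(r)=r^2$ and $|z|=10$. By Hardy's inequality,
\[
\sE(f)=\int_{\R^d}|\nabla f|^2dx+\int_{B(0,1)}\int_{B(z,1)}\frac{(f(x)-f(y))^2}{|x|^2}\,dy\,dx
\]
is a regular Dirichlet form on $H^1(\R^d)$. It satisfies $\PI$. It satisfies $\CAP$ because $J(B(x,r)\times\R^d)\le cr^{d-2}$ for all $x$ and $r$. However, $\nu_1(B(0,r))\asymp r^{d-2}$ for $r\le1$. Thus the inequality in $\AT$ holds with $\delta=0$ and with no $\delta>0$. Statements (2) and (3) of Theorem \ref{t:main} therefore fail.
\end{example}

\begin{example}
In \cite{CKW1,CKW3}, heat kernel upper bounds are characterized by an upper bound on $J$, the Faber--Krahn inequality and the cut-off Sobolev inequality. We show, on a discrete space, that $\CAP$ cannot replace the last condition.

Take $M=\Z^4$ with the maximum norm and counting measure, and let $\Phi(r)=r^4$. Let $H=\Z^2\times\{(0,0)\}$ and $e_4=(0,0,0,1)$. Let $\mathcal Q_n$ be the partition of $M$ into cubes with $3^{4n}$ points, centered at $3^n\Z^4$. Define
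\[
\sE(f)=\sum_{\substack{x,y\in H\\|x-y|=1}}(\partial f)^2+\sum_{n\ge1}3^{-8n}\sum_{Q\in\mathcal Q_n}\ \sum_{x,y\in Q\setminus H}(\partial f)^2+(f(0)-f(e_4))^2 .
\]
The process is irreducible and conservative, and $J(x,y)\le c|x-y|^{-8}$.

Let $f$ be supported in a finite non-empty set $A$. By the Faber--Krahn inequality on $\Z^2$, the first sum is at least $c|A|^{-1}\sum_Hf^2$. Choose $n\ge1$ with $3^{4n}\asymp|A|$ and $|Q\setminus H|\ge2|A|$ for all $Q\in\mathcal Q_n$. The $n$-th term of the second sum is then at least $c|A|^{-1}\sum_{H^c}f^2$. Thus
\[
\sE(f)\ge c|A|^{-1}\|f\|_2^2 ,
\]
which is the Faber--Krahn inequality for $\Phi$ at all scales $r\ge1$.

Let $B$ be a ball of radius $r\ge1$, and choose $n\ge0$ with $3^n\le r<3^{n+1}$. On $H$, let $\varphi$ be the usual Lipschitz cut-off function for $B\subset2B$. Outside $H$, let $\varphi$ be the indicator of the union of the cubes in $\mathcal Q_n$ that meet $B$. Then
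\[
\sE(\varphi)\le c+c\sum_{k>n}3^{-8k}\,r^4\,3^{4k}\le c .
\]
This is $\CAP$ for $r\ge1$. For $r<1$ it holds because the jump rates are bounded.

The upper bound $p(t,x,y)\le ct|x-y|^{-8}$ would imply $\P^x(|X_{r^2}-x|\ge r)\le cr^{-2}$. But a process started at $x\in H$ is a finite-range random walk on $H$ until it hits $0$. By the central limit theorem, this probability is bounded below when $r$ is large and $x\in H$ is sufficiently far from $0$. So the upper bound fails.
\end{example}

\end{document}
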